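\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thrm}{Theorem}
\renewcommand{\thethrm}{\Alph{thrm}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathbb X}
\newcommand{\A}{\mathcal A}
\newcommand{\Ap}{\mathbb N[v,v^{-1}]}
\newcommand{\U}{\mathbf U}
\newcommand{\Ui}{\dot{\mathbf U}^\imath}
\newcommand{\B}{\mathbf B}
\newcommand{\Bi}{\dot{\mathbf B}^\imath}
\newcommand{\f}{\mathbf f}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
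\newcommand{\oK}{\overline{\mathcal K}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\vs}{\varsigma}
\newcommand{\dimv}{\operatorname{\underline{dim}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\avg}{avg}

\title{Lagrangian quiver Grassmannians and quantum symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Flag varieties of finite and affine classical type give positivity for the
canonical bases of certain coideal subalgebras of quantum groups of type $A$.
In this paper we treat quasi-split quantum symmetric pairs of symmetric
Kac--Moody type, assuming that any two vertices fixed by the diagram involution
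are joined by an even number of edges. We realize the Bao--Wang canonical basis
of the modified coideal algebra by simple perverse sheaves on varieties of
Lagrangian submodules of orthogonal quiver representations. We prove that this
basis is positive with respect to multiplication, comultiplication, the imbedding
into the quantum group, and the bilinear pairing. As a consequence, it descends
to the $\imath$canonical basis of every simple integrable highest weight module,
and these bases are positive as well.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

\subsubsection{}
Beilinson, Lusztig and MacPherson \cite{BLM90} obtained the modified quantum
group of type $A$ from convolution on pairs of partial flags. Their construction
extends to affine type $A$ \cite{GV93, Lu99, SV00, Mc12}, and in both settings
the decomposition theorem gives positivity of the canonical basis. Lusztig
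\cite[25.4.2]{Lu93} conjectured positivity under multiplication and
comultiplication for the modified quantum group $\dot\U$ of any symmetric Cartan
datum. Webster \cite{We15} settled the multiplication in finite type. Fang and He
\cite{FH26a, FH26b} have recently proved the whole conjecture, together with
positivity of the bilinear form, by an algebraic thickening construction.

\subsubsection{}
Quantum groups are the diagonal case of the quantum symmetric pairs
$(\U,\U^\imath)$ of Letzter and Kolb \cite{Le02, Ko14}. Bao and Wang
\cite{BW18, BW21} constructed a canonical basis $\Bi$ of the modified coideal
algebra $\Ui$, and $\imath$canonical bases of highest weight modules.

Much less is known about positivity here. In quasi-split finite type AIII, flags
of type $B/C$ \cite{BKLW18} led to positivity for the multiplication and the
bilinear form \cite{LW18} and for the comultiplication \cite{FL21}; see
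\cite{Bao25} for modules. Fan, Lai, Li, Luo and Wang
\cite[Theorem~C and its variants]{FLLLW} proved these three properties for the
four families arising from affine flags of type $C$, namely the reflections of
the Dynkin diagram of affine type $A$. To our knowledge these and the diagonal
pairs are the only families for which the three properties have been established.
Brundan, Wang and Webster \cite{BWW25} have categorified quasi-split coideal
algebras of symmetric type. Their indecomposable objects give a basis with
positive multiplication, but we know of no general identification of it with $\Bi$.

\subsection{The goal: symmetric Kac--Moody type}

The goal of this paper is to extend the positivity theorem of \cite{FLLLW} beyond
affine type $A$. Let $(I,\cdot)$ be a symmetric Cartan datum with an involution
$\tau$. We assume throughout that
\begin{equation}\label{E}\tag{E}
i\cdot j \text{ is even whenever } \tau i=i \text{ and } \tau j=j.
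\end{equation}
The coideal subalgebra $\U^\imath\subset\U$ is generated by its Cartan part and
the elements
\begin{equation}\label{param}
B_i=F_i+v^{\vs_i}E_{\tau i}K_i^{-1}\qquad(i\in I).
\end{equation}
Here $\vs_i=-1$ if $\tau i=i$, and otherwise the $\vs_i\in\N$ are arbitrary
subject to $\vs_i+\vs_{\tau i}=-i\cdot\tau i$. This is the setting of the
introduction of \cite{BWW25}.

Condition \eqref{E} holds for every involution without fixed points, for every
involution whose fixed vertices are pairwise non-adjacent, and for $\tau=1$ when
the Cartan matrix is even. In affine type it holds for the four families of
\cite{FLLLW}, and also for the half-turn of $A^{(1)}_{2r-1}$ and the involutions
of $D_n^{(1)}$ exchanging its two ends. We do not treat diagrams in which two
fixed vertices are joined by an odd number of edges, such as the split types $ADE$
of rank at least two. Our statements concern the Bao--Wang basis for the
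parameters \eqref{param}. The basis in \cite{FLLLW} is defined geometrically, with
a differently normalized imbedding, and we do not carry out the comparison here.

\subsection{An overview}

\subsubsection{}
Our main result is the following.

\begin{thrm}[Theorems~\ref{thm:mult}, \ref{thm:comult}, Corollary~\ref{cor:form}]
\label{thm:A}
Assume \eqref{E}. The structure constants of $\Bi$ lie in $\Ap$ for
\begin{enumerate}
\item the multiplication of $\Ui$;
\item the comultiplication, with respect to the basis $\Bi\otimes\dot\B$ of
$\Ui\otimes\dot\U$;
\item the maps $u\mapsto u1_\lambda$ from $\Ui$ to $\dot\U$, with respect to
Lusztig's basis $\dot\B$.
\end{enumerate}
Moreover, $(b,b')\in\delta_{b,b'}+v^{-1}\N[[v^{-1}]]$ for all $b,b'\in\Bi$.
\end{thrm}

For diagonal pairs this recovers the theorem of Fang and He, whose results we do
not use.

By construction, a given element of $\Bi$ is compatible with the simple module
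$V(\lambda)$ only for $\lambda\gg0$. Compatibility for all $\lambda$ is the
stability conjecture \cite[Remark~6.18]{BW18}, which Watanabe \cite{Wa23} proved
in locally finite type. Theorem~\ref{thm:A} gives it also when some
$i\cdot\tau i\le-2$.

\begin{thrm}[Theorem~\ref{thm:stab}, Corollary~\ref{cor:mod}]\label{thm:B}
Assume \eqref{E}, and let $\lambda$ be any dominant weight. The nonzero vectors
$b\eta_\lambda$, for $b\in\Bi$, form the $\imath$canonical basis of $V(\lambda)$.
The elements of $\Bi$ act on this basis with coefficients in $\Ap$, and its
transition matrix to the canonical basis has entries in $\N[v^{-1}]$.
\end{thrm}

\subsubsection{}
Condition \eqref{E} allows us to orient the diagram so that $\tau$ reverses
arrows. Let $P$ be a large truncated projective module of the resulting quiver.
We replace the self-dual lattice chains of \cite{FLLLW} by Lagrangian submodules
of the orthogonal extensions of $P^*$ by $P$. The generators $B_j$ act by Hecke
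correspondences on the variety $Z$ of such submodules.

In contrast to flag varieties, these correspondences are not smooth over $Z$, and
the relations of $\Ui$ fail along a closed subset. We therefore discard all simple
perverse sheaves generated from this subset. The key point is that the discarded
sheaves are asymptotically orthogonal to the monomials in the $B_j$, so that the
canonical basis survives.

\begin{thrm}[Theorem~\ref{thm:real}]
Any finite subset of $\Bi\cap\Ui1_\zeta$ is realized, for $P$ large enough, by
pairwise non-isomorphic simple perverse sheaves on $Z$ which are not discarded.
\end{thrm}

\subsubsection{}
Several ingredients come from earlier work. Self-dual quiver representations were
used for canonical bases in \cite{En09, VV11} and for Hall modules in
\cite{Yo16}. Quiver Grassmannians of a projective plus an injective module appear
in \cite{CFR12}. Zheng \cite{Zh14} discards a different class of sheaves in order
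to realize highest weight modules. We recognize the canonical basis by almost
orthonormality, as in \cite{Lu93, Mc12, LW18}, and we obtain the comultiplication
by hyperbolic localization, as in \cite{FL21, FLLLW}.

\subsection{The organization}

The paper has two parts. Part~\ref{part1} contains the realization.
Section~\ref{sec:prelim} collects the algebraic facts we need,
Section~\ref{sec:var} introduces $Z$ and counts its points, and
Section~\ref{sec:real} identifies the canonical basis. Part~\ref{part2} contains
the applications to multiplication (Section~\ref{sec:mult}), comultiplication
(Section~\ref{sec:comult}) and modules (Section~\ref{sec:stab}).

Notation: $\N=\{0,1,2,\dots\}$, $\A=\Z[v,v^{-1}]$, and
$(p|\nu)=\sum_ip_i\nu_i$. An element of a module with a given basis is
\emph{positive} if its coefficients lie in $\Ap$.

\part{Lagrangian quiver Grassmannians and canonical bases}\label{part1}

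\section{Constructions in modified coideal algebras}\label{sec:prelim}

This section is a review. We recall the canonical bases and describe the bilinear
form through a limit of highest weight modules; compare \cite{BW18, BWW25}.

\subsection{Canonical bases}

We follow \cite{Lu93}. Fix a root datum, regular on both sides, with weight
lattice $\X$, to which $\tau$ extends. Write $\lambda_i$ for the value of the
$i$th simple coroot on $\lambda\in\X$. The comultiplication is given by
$\Delta(E_i)=E_i\otimes1+K_i\otimes E_i$ and
$\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i$. Let $V(\lambda)$ be the simple
module of dominant highest weight $\lambda$, with highest weight vector
$\eta_\lambda$.

Let $\f=\bigoplus_{\nu\in\N[I]}\f_\nu$ be Lusztig's algebra, with generators
$\theta_i$ and canonical basis $\B=\bigsqcup\B_\nu$. Put $\hgt b=\sum\nu_i$ for
$b\in\B_\nu$. For the usual form on $\f$, the adjoint $\theta_i^\dagger$ of left
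multiplication by $\theta_i$ satisfies
\begin{equation}\label{boson}
\theta_i^\dagger1=0,\qquad
\theta_i^\dagger\theta_j=v^{i\cdot j}\theta_j\theta_i^\dagger
+\delta_{ij}(1-v^{-2})^{-1}.
\end{equation}
We use two results of Lusztig \cite[14.4.13, 25.2.1]{Lu93}.
\begin{enumerate}
\item[(L1)] For $b,b'\in\B$, the product $bb'$ is positive and
$(b,b')\in\delta_{b,b'}+v^{-1}\N[[v^{-1}]]$.
\item[(L2)] For $b\in\dot\B$, the vector $b\eta_\lambda$ is zero or belongs to
the canonical basis of $V(\lambda)$.
\end{enumerate}

The idempotents $1_\zeta$ of $\Ui$ are indexed by $\X_\imath=\X/(1+\tau)\X$. For
$\zeta=\bar\lambda$ put $\zeta_i=\lambda_i-\lambda_{\tau i}$. We say that
$p\in\Z^I$ \emph{represents} $\zeta$ if $p_i-p_{\tau i}=\zeta_i$ for all $i$, and
$p_i\equiv\lambda_i\pmod 2$ whenever $\tau i=i$.

The space $\Ui1_\zeta$ is spanned by the monomials
$B_\bi1_\zeta=B_{i_1}\cdots B_{i_m}1_\zeta$, and these are fixed by the bar
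involution. Let $\Ui_{\zeta,m}$ be the span of those of length $|\bi|\le m$.

For $\tau j\ne j$ put $B_j^{(a)}=B_j^a/[a]!$. For $\tau j=j$, the
$\imath$divided power $B_j^{(a)}1_{\bar\lambda}$ is a polynomial in $B_j$ of
degree $a$, with leading coefficient $1/[a]!$, which depends only on the parity of
$\lambda_j$. If $n\in\N$ has this parity, then in the simple module $V(n)$ of
quantum $\mathfrak{sl}_2$ we have \cite{BeW18}
\begin{equation}\label{rank1}
B_j^{(a)}\eta_n\in\textstyle\sum_k\A F_j^{(k)}\eta_n .
\end{equation}
A \emph{divided monomial} is a product of $\imath$divided powers.

\begin{thm}[{\cite[\S\S6--7]{BW21}}]\label{thm:BW}
\begin{enumerate}
\item
The rule $u\eta_\lambda\mapsto\bar u\eta_\lambda$, for $u\in\Ui$, defines an
involution of $V(\lambda)$. For each $b\in\B$ with $b^-\eta_\lambda\ne0$ there is
a unique invariant vector in
\begin{equation}\label{iCB}
b^-\eta_\lambda+\sum_{\hgt b'<\hgt b}v^{-1}\Z[v^{-1}]\,b'^-\eta_\lambda .
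\end{equation}
These vectors form the $\imath$canonical basis of $V(\lambda)$.
\item
For $b\in\B_\nu$ and $\zeta\in\X_\imath$ there is a unique
$b_\zeta\in1_{\zeta-\bar\nu}\Ui1_\zeta$ such that $b_\zeta\eta_\lambda$ is the
vector in \emph{(1)} for all $\lambda\gg0$ with $\bar\lambda=\zeta$. It is
bar-invariant. The set $\Bi=\{b_\zeta\}$ is a basis of $\Ui$, and its $\A$-span
contains all divided monomials.
\end{enumerate}
\end{thm}

\subsection{The bilinear form}

For $\nu\in\N[I]$ put
\begin{equation}\label{kappa}
\kappa_j(\nu)=1+\vs_j-\zeta_j+(j-\tau j)\cdot\nu .
\end{equation}
Let $\bar\lambda=\zeta$ and $x\in\f_\nu$. By \cite[3.1.6]{Lu93},
\[
B_jx^-\eta_\lambda=\big(\theta_jx+v^{\kappa_j(\nu)}\theta_{\tau j}^\dagger x
+v^{-\lambda_j-\lambda_{\tau j}}x'\big)^-\eta_\lambda,
\]
where $x'\in\f_{\nu-\tau j}$ does not depend on $\lambda$. The map
$x\mapsto x^-\eta_\lambda$ is injective in any bounded range of heights for
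$\lambda\gg0$. Hence the vectors $u\eta_\lambda$ have a $v^{-1}$-adic limit
$\varphi(u)\in\f$ as $\lambda\to\infty$. The linear map $\varphi:\Ui1_\zeta\to\f$
satisfies
\begin{equation}\label{fock}
\varphi(1_\zeta)=1,\qquad \varphi(B_ju)=\mathsf B_j\varphi(u),\qquad
\mathsf B_j|_{\f_\nu}=\theta_j+v^{\kappa_j(\nu)}\theta^\dagger_{\tau j}.
\end{equation}
The bilinear form on $\Ui1_\zeta$ is $(u,u')=(\varphi(u),\varphi(u'))$, and
different $\zeta$ give orthogonal subspaces. It is the limit of the contravariant
forms $(u\eta_\lambda,u'\eta_\lambda)$.

\begin{lem}\label{lem:tri}
\begin{enumerate}
\item We have $(b_\zeta,b'_\zeta)\in\delta_{b,b'}+v^{-1}\Z[[v^{-1}]]$.
\item The $b_\zeta$ with $\hgt b\le m$ form a basis of $\Ui_{\zeta,m}$. Each is an
$\A$-combination of divided monomials of degree at most $m$.
\item If $u\in\Ui_{\zeta,m}$ and $\hgt b=m$, then the coefficient of $b_\zeta$ in
$u$ equals that of $b$ in $\varphi(u)$.
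\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{iCB}, we have
$\varphi(b_\zeta)\in b+\sum_{\hgt b'<\hgt b}v^{-1}\Z[[v^{-1}]]b'$. This gives (1)
and shows that $\varphi$ is bijective. By \eqref{fock}, $\varphi(B_\bi1_\zeta)$ is
$\theta_\bi$ plus terms of smaller height. This gives (3) and the first half
of (2).

Write $b$ as an $\A$-combination of products of the $\theta_j^{(a)}$, and replace
each $\theta_j^{(a)}$ by $B_j^{(a)}$. The result differs from $b_\zeta$ by an
$\A$-combination of elements $b'_\zeta$ with $\hgt b'<\hgt b$. The rest of (2)
follows by induction.
\end{proof}

\subsection{Diagonal type}\label{sec:diag}

Let $\hat I=I\times\{-1,0,1\}$ be the union of three copies of the diagram, with
involution $(i,a)\mapsto(\tau i,-a)$ and $\vs_{(i,0)}=\vs_i$. It satisfies
\eqref{E}. Its modified coideal algebra is $\Ui\otimes\dot\U$, with
\[
B_{(j,0)}=B_j\otimes1,\qquad B_{(j,1)}=1\otimes F_j,\qquad
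B_{(j,-1)}=1\otimes E_{\tau j};
\]
see \cite[Remark~4.10]{BW18}. By \cite[24.3.3, 25.2.1]{Lu93}, its canonical basis
is $\Bi\otimes\dot\B$. In the same way $I\times\{-1,1\}$ gives $\dot\U$ and
$\dot\B$.

\section{Lagrangian submodules and Hecke correspondences}\label{sec:var}

In this section we define the variety $Z$ and its Hecke correspondences. We then
show that counting points on $Z$ approximates the bilinear form of $\Ui$.

\subsection{The variety $Z$}

By \eqref{E}, we can orient the diagram to obtain a quiver $Q$ with an involution
on arrows, taking $h:i\to j$ to $\tau h:\tau j\to\tau i$. For $i\neq\tau i$ we
arrange that there are $\vs_i$ arrows $i\to\tau i$, all fixed by $\tau$. The edges
between two fixed vertices are oriented half in each direction. The Euler form
$\langle\mu,\nu\rangle=\sum_i\mu_i\nu_i-\sum_{i\to j}\mu_i\nu_j$ satisfies
\[
\langle\mu,\nu\rangle+\langle\nu,\mu\rangle=\mu\cdot\nu,\qquad
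\langle\tau\mu,\tau\nu\rangle=\langle\nu,\mu\rangle,\qquad
\langle j,\tau j\rangle=-\vs_j .
\]
Put $\chi(\nu)=\frac12\big(\langle\tau\nu,\nu\rangle+\sum_j\vs_{\tau j}\nu_j\big)$.
Then
\begin{equation}\label{chi}
\chi(\nu+j)-\chi(\nu)=\langle\tau\nu,j\rangle .
\end{equation}

We work over a finite field $\F$ of odd characteristic and its extensions. A
\emph{module} is a finite-dimensional nilpotent representation $(X_i,x_h)$ of $Q$.
Let $S_j$ be the simple modules and $J$ the ideal generated by the arrows. Let
$\Ker_jX$ be the kernel of $\bigoplus_{h:i\to j}X_i\to X_j$. Then $\Hom(X,S_j)$ is
dual to the cokernel of this map, and $\Ext^1(X,S_j)$ is dual to $\Ker_jX$.

The dual module $X^*$ has $(X^*)_i=(X_{\tau i})^*$ and
$x_h\xi=-\xi\circ x_{\tau h}$. We give $X\oplus X^*$ the hyperbolic symmetric
form. Let $\cE(X)$ be the space of families of maps $e_h:X^*_i\to X_j$, for
$h:i\to j$, such that $\xi'(e_h\xi)=-\xi(e_{\tau h}\xi')$. Let $\Lambda(X)$ be the
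space of graded skew maps $X^*\to X$. Counting dimensions gives
\begin{equation}\label{chi2}
\dim\Lambda(X)-\dim\cE(X)=\chi(\dimv X).
\end{equation}

Fix $p\in\N^I$ and $L\ge2$. Let $P=P(p,L)$ be the projective $\F Q/J^L$-module with
top $\bigoplus S_i^{p_i}$, and put $\cE=\cE(P)$. For $e\in\cE$, let $M_e$ be the
space $P\oplus P^*$ on which $h$ acts by $x_h+e_h$. The adjoint of $h$ is
$-\tau h$, so the orthogonal of a submodule is a submodule. A graded subspace $U$
is \emph{Lagrangian} if $U=U^\perp$.

\begin{Def}
Let $Z=Z(p,L)$ be the variety of pairs $z=(e,U)$, where $e\in\cE$ and $U$ is a
Lagrangian submodule of $M_e$ with $\dim P/(P\cap U)<L$. For such $z$ put
\[
N=P\cap U,\qquad X=P/N,\qquad \nu(z)=\dimv X,\qquad |z|=\dim X .
\]
Let $Z_m$ be the closed subvariety where $|z|\le m$.
\end{Def}

The variety $Z$ is projective over $\cE$, and $Z_0\cong\cE$. Let $G$ be the group
of graded isometries of $P\oplus P^*$ which preserve $P$ and restrict to module
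automorphisms of $P$. It is connected, and it acts on $\cE$ and $Z$.

We have $P+U=N^\perp$, $U/N\cong X^*$ and $N\supset J^{|z|}P$. For $\nu=\nu(z)$ put
\[
p_j(z)=p_j(\nu)=p_j+\langle\tau\nu-\nu,j\rangle,\qquad d_j(z)=p_j(z)-1 .
\]
These numbers depend only on $\dimv U=\dimv P+\tau\nu-\nu$. If $p$ represents
$\zeta$, then $p(\nu)$ represents $\zeta-\bar\nu$. Since
$\Ker_jP=\bigoplus_{i\to j}(J^{L-1}P)_i$, we have
$\Ker_jP\subset\Ker_jU\subset\Ker_j(P+U)$, and
\begin{equation}\label{hom}
\dim\Hom(U,S_j)=p_j(z)+\dim(\Ker_jU/\Ker_jP).
\end{equation}

\begin{Def}
A point $z$ is \emph{$j$-regular} if $\Ker_jU=\Ker_jP$, and \emph{regular} if this
holds for all $j$. It is \emph{generic} if $\Ker_j(P+U)=\Ker_jP$ for all $j$. Let
$Z^\circ$ be the open set of regular points.
\end{Def}

Generic points are regular. The next lemma says that a regular point can replace
$P$ as the origin.

\begin{lem}\label{lem:origin}
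If $z=(e,U)\in Z_m$ is regular and $1\le L'\le L-m$, then
$U/J^{L'}U\cong P(p(z),L')$.
\end{lem}

\begin{proof}
By \eqref{hom}, the top of $U$ has dimension vector $p(z)$. It suffices to show
that, for $a\le L'-2$, the surjections
\[
\textstyle\bigoplus_{h:i\to j}(J^aU/J^{a+1}U)_i\longrightarrow
(J^{a+1}U/J^{a+2}U)_j
\]
are injective. Suppose that $y_h\in J^aU$ and $\sum x_hy_h\in J^{a+2}U$. After
changing the $y_h$ by elements of $J^{a+1}U$, we may assume that
$(y_h)\in\Ker_jU$. By regularity,
$y_h\in J^{L-1}P\subset J^{L-1-m}U\subset J^{a+1}U$.
\end{proof}

\subsection{Hecke correspondences}

A \emph{$j$-step} $z\to z'$ is a pair of points $z=(e,U)$, $z'=(e,U')$ with
$U/(U\cap U')\cong S_j$. Its reverse is a $\tau j$-step. The step is
\emph{ascending} if $N\not\subset U'$, and \emph{descending} otherwise. The
$j$-steps form a closed subvariety of $Z\times_\cE Z$. (For $\tau j=j$, recall
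that the parity of $\dim U_j\cap U'_j$ is locally constant.) We have
$\dimv U'=\dimv U-j+\tau j$. So if $p$ represents $\zeta$, then \eqref{kappa}
gives
\begin{equation}\label{adj}
d_{\tau j}(z')-d_j(z)=\kappa_j(\nu(z)).
\end{equation}

\begin{lem}\label{lem:step}
\begin{enumerate}
\item The $j$-steps starting at $z\in Z_{L-2}$ are parametrized by
$\mathbb P\Hom(U,S_j)$, through $U\cap U'=\ker\phi$.
\item If $z\to z'$ is a $j$-step and $z'$ is $j$-regular, then $z$ is $j$-regular.
\item Exactly one of a step and its reverse is ascending. The ascending $j$-steps
$z\to z'$ with given end $z'$ correspond bijectively to the submodules
$Y\subset X'$ isomorphic to $S_j$, and then $X=X'/Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H\subset U$ be a submodule with quotient $S_j$. The plane $H^\perp/H$ has
dimension vector $j+\tau j$. Every arrow acts on it by zero, because $Q$ has no
loops and an arrow fixed by $\tau$ acts by a skew form on a line. The plane has
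exactly two graded isotropic lines. One is $U/H$ and the other is $U'/H$. This
proves (1).

The modules $U$ and $H$ differ only at $j$. Hence
$\Ker_jU=\Ker_jH\subset\Ker_jU'$, which proves (2).

As $P$ is Lagrangian, the image of $P\cap H^\perp$ in $H^\perp/H$ is a graded
isotropic line. If it is $U/H$, then $N\not\subset U'$ and $N'=N\cap H$, so that
$N/N'\cong S_j$. If it is $U'/H$, the same holds for the reverse step. Finally,
given $z'$ and $Y=N/N'$, the unique ascending step with these data is obtained
from $H=U'\cap N^\perp$ and $U=H+N$.
\end{proof}

\subsection{Counting points}\label{sec:count}

Fix $\zeta\in\X_\imath$, a vector $p^0$ representing it, and integers $r\ge0$ and
$L\ge2r+2$. We take
\[
p=p^0+(2t,\dots,2t),\qquad t\gg0 .
\]
The letter $C$ denotes constants which may depend on $Q,p^0,r,L$, but
\emph{not on $t$ or on the finite field}. In this subsection we work over an
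extension $\F_q$ of $\F$, and $v$ is either square root of $q$.

For functions on $Z(\F_q)$ put
\[
(B_jF)(z')=\sum_{j\text{-steps }z\to z'}v^{-d_j(z)}F(z),\qquad
(F,F')_Z=|\cE(\F_q)|^{-1}\sum_zF(z)F'(z).
\]
Let $F_\emptyset$ be the characteristic function of $Z_0$. For words of length at
most $2r$, let $F_{j\bi}$ be equal to $B_jF_\bi$ on $Z^\circ$ and to zero
elsewhere, and put $F'_{j\bi}=B_jF_\bi-F_{j\bi}$.

\begin{prop}\label{prop:count}
For words of length at most $2r$, we have
\[
\big|(F_\bi,F_\bj)_Z-(B_\bi1_\zeta,B_\bj1_\zeta)\big|\le q^{C-2t},\qquad
(F'_{j\bi},F'_{j\bi})_Z\le q^{C-2t}.
\]
\end{prop}

\begin{proof}
For functions supported on $Z_{2r}$ we use the norms
\[
\|F\|_\infty=\max_z q^{t|z|}|F(z)|,\qquad
\|F\|_1=|\cE(\F_q)|^{-1}\sum_zq^{-t|z|}|F(z)| .
\]
Clearly $|(F,F')_Z|\le\|F\|_1\|F'\|_\infty$.

\emph{Step 1: the operators are bounded.}
Let $z\in Z_{2r}$. Since $\dim(P+U)/P\le2r$, the last term of \eqref{hom} is at
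most $C$. By Lemma~\ref{lem:step}, $z$ has at most $q^{2t+C}$ neighbours $z'$ with
$|z'|=|z|+1$, at most $q^C$ neighbours with $|z'|=|z|-1$, and no others. Also
$|v^{-d_j(z)}|\le q^{C-t}$. Hence, on functions supported on $Z_{2r-1}$, the
operator $B_j$ has norm at most $q^C$ for both norms. In particular
$\|F_\bi\|_\infty$ and $\|F'_{j\bi}\|_\infty$ are at most $q^C$.

\emph{Step 2: most points are generic.}
Fix a submodule $N\subset P$ whose quotient $X$ has dimension vector $\nu$, with
$\dim X\le2r$. The Lagrangian subspaces $U$ with $P\cap U=N$ correspond to the
graphs, in $N^\perp/N=X\oplus X^*$, of the elements $\sigma\in\Lambda(X)$. Such a
$U$ is a submodule of $M_e$ if and only if the image of $e$ under the surjection
$\cE\to\cE(X)$ is $(\sigma x_h-x_h\sigma)_h$. By \eqref{chi2}, there are exactly
$q^{\chi(\nu)}|\cE(\F_q)|$ points with the given $N$.

Fix $\sigma$ as well, so that $e$ runs over a coset of the kernel of
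$\cE\to\cE(X)$. If the point is not generic, then for some $j$ there is a nonzero
tuple $(\xi_h)\in\bigoplus_{h:i\to j}X_i^*$ with
\begin{equation}\label{nongen}
\textstyle\sum_he_h\xi_h\in(JP)_j .
\end{equation}
Here $X^*\subset P^*$ is the annihilator of $N$. There are at most $q^C$ such
tuples. Fix one, and choose $h:i\to j$ and $w\in P_{\tau i}$ with $\xi_h(w)=1$.
For $y\in N_j$, add the map $\xi\mapsto\xi(w)y$ to $e_h$ and the map
$\xi\mapsto-\xi(y)w$ to $e_{\tau h}$. This preserves the coset. It also adds $y$ to
the sum in \eqref{nongen}, because the second map vanishes on $X^*$. The image of
$N_j$ in $(P/JP)_j$ has dimension at least $p_j-\nu_j$. So \eqref{nongen} holds on
a proportion at most $q^{\nu_j-p_j}$ of the coset. Thus the proportion of
non-generic points with the given $N$ is at most $q^{C-2t}$.

We have $|\Hom(P,X)|=q^{(p|\nu)}$, and a non-surjective map lands in one of at most
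$q^C$ maximal submodules. So the number of $N$ with $P/N\cong X$ is
\begin{equation}\label{surj}
q^{(p|\nu)}(1-\varepsilon)/|\Aut X|,\qquad 0\le\varepsilon\le q^{C-2t}.
\end{equation}
There are at most $q^C$ isomorphism classes of $X$. It follows that
\begin{equation}\label{norms}
\|F\|_1\le q^C\|F\|_\infty,\qquad
\|F\|_1\le q^{C-2t}\|F\|_\infty\ \text{ if $F$ vanishes at generic points.}
\end{equation}
In particular $\|F'_{j\bi}\|_1\le q^{C-2t}$, which gives the second assertion.

\emph{Step 3: comparison with the Hall algebra.}
Consider finitely supported functions on isomorphism classes of modules, with the
form $(f,g)=\sum f(X)g(X)/|\Aut X|$. Define
\begin{align*}
(\theta_jf)(X)&=v^{1+\langle\nu,j\rangle}\sum_{S_j\cong Y\subset X}f(X/Y)
&&(\dimv X=\nu+j),\\
(\theta_j^\dagger f)(X)&=\frac{v^{1-\langle\nu,j\rangle}}{q-1}
\avg_{\xi\in\Ext^1(X,S_j)}f(E_\xi)&&(\dimv X=\nu),
\end{align*}
where $E_\xi$ is the middle term of $\xi$. The first operator is right
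multiplication by $v[S_j]$ in the twisted Hall algebra. The second is its adjoint,
by Riedtmann's formula. By Green's theorem they satisfy \eqref{boson}; see
\cite{Gr95} or \cite[Lecture~1]{Sch06}. Define $\mathsf B_j$ by \eqref{fock}, and
put $f_\bi=\mathsf B_{i_1}\cdots\mathsf B_{i_m}1$. These functions do not depend on
$t$ and are bounded by $q^C$. Moreover
$(f_\bi,f_\bj)=(B_\bi1_\zeta,B_\bj1_\zeta)$, since \eqref{boson} and adjointness
compute both sides.

Put $c_\nu=v^{-(p|\nu)-\chi(\nu)}$ and $(\Phi f)(z)=c_{\nu(z)}f(X)$. Then
$\|\Phi f_\bi\|_\infty\le q^C$, and Step 2 gives
\begin{equation}\label{iso}
|(\Phi f_\bi,\Phi f_\bj)_Z-(f_\bi,f_\bj)|\le q^{C-2t}.
\end{equation}
By \eqref{chi},
\begin{equation}\label{c}
c_{\nu+j}=v^{-p_j(\nu)-\langle\nu,j\rangle}c_\nu .
\end{equation}

Let $f=f_\bi$ with $|\bi|<2r$. We evaluate $B_j\Phi f$ at a generic point
$z'\in Z_{2r}$, and write $\nu'=\nu(z')$. By Lemma~\ref{lem:step}(3) and \eqref{c},
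the ascending steps contribute exactly $(\Phi\theta_jf)(z')$.

Put $i=\tau j$. The descending $j$-steps $z\to z'$ correspond to the lines in
$\Hom(U',S_i)$ spanned by maps $\phi$ with $\phi|_{N'}\ne0$. For such a step we
have $X\cong(P+U')/\ker\phi=E_{\partial\phi}$, where
$\partial:\Hom(U',S_i)\to\Ext^1(X',S_i)$ is the connecting map of
\[
0\to U'\to P+U'\to X'\to0 .
\]
Since $z'$ is generic, the map $\Ext^1(P+U',S_i)\to\Ext^1(U',S_i)$ is bijective,
and so $\partial$ is surjective. There are $q^{p_i(z')}$ maps $\phi$, of which at
most $q^C$ vanish on $N'$. Hence the descending steps contribute
\[
v^{-d_j(z)}c_{\nu'+i}\Big(\frac{q^{p_i(z')}}{q-1}\avg_\xi f(E_\xi)+\varepsilon\Big),
\qquad|\varepsilon|\le q^C .
\]
By \eqref{adj} and \eqref{c}, the main term is
$v^{\kappa_j(\nu'+i)}(\Phi\theta_i^\dagger f)(z')$. The error term has absolute
value at most $q^{C-2t-t|z'|}$.

We treat the non-generic points by Step 1 and \eqref{norms}, and obtain
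\[
\|B_j\Phi f_\bi-\Phi f_{j\bi}\|_1\le q^{C-2t}.
\]
Now
\[
F_{j\bi}-\Phi f_{j\bi}=B_j(F_\bi-\Phi f_\bi)+(B_j\Phi f_\bi-\Phi f_{j\bi})-F'_{j\bi}.
\]
By induction, $\|F_\bi-\Phi f_\bi\|_1\le q^{C-2t}$ for all $|\bi|\le2r$. Together
with \eqref{iso}, this proves the first assertion.
\end{proof}

\section{Realization of the canonical basis}\label{sec:real}

In this section we pass from functions to sheaves, introduce the sheaves to be
discarded, and identify the canonical basis. We keep the setting of
Section~\ref{sec:count}, but $v$ is again an indeterminate.

\subsection{Grothendieck groups}

We work with $G$-equivariant mixed $\Ql$-complexes \cite{BBD82, BL94}, and enlarge
$\F$ when necessary. Fix a half Tate twist and put $\{1\}=[1](\frac12)$. By a
\emph{simple sheaf} we mean a geometrically simple equivariant perverse sheaf,
pure of weight $0$, considered up to isomorphism over $\overline\F$. Let $\cK_m$ be
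the free $\A$-module on the simple sheaves supported on $Z_m$. A complex $A$
supported on $Z_m$ has the class
\[
[A]=\sum_{k,w}(-1)^k(-v)^w\,[\operatorname{gr}^W_w{}^pH^kA]\in\cK_m .
\]
This is additive in triangles, $[A\{1\}]=v^{-1}[A]$, and the class of a pure
complex of weight $0$ is positive.

Two models of a simple sheaf differ by a constant twist of weight $0$. Hence
pullback, direct image with compact supports and tensor product descend to these
groups. Trace functions over all finite extensions determine the class of a
complex \cite[1.1.2]{La87}. So identities between such operations, with
coefficients polynomial in $q=v^2$, may be checked on functions.

Define $([A],[A'])_Z=[R\Gamma_c(Z,A\otimes A')]\in\A$. We recall that
\begin{equation}\label{van}
H^k_c(Z,A\otimes A')=0\quad\text{for } A\in{}^pD^{\le a},\ A'\in{}^pD^{\le0},\ k>a .
\end{equation}
For simple sheaves, $H^0_c(Z,\cS\otimes\cS')$ is dual to
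$\Hom(\cS',\mathbb D\cS)$, and $H_c^k$ has weights at most $k$. Therefore
\begin{equation}\label{orth}
(\cS,\cS')_Z\in\delta_{\cS',\mathbb D\cS}+v^{-1}\Z[v^{-1}].
\end{equation}

Let $s$ and $s'$ be the maps sending a $j$-step to its start and its end. For $A$
supported on $Z_{L-2}$ put
\[
B_jA=s'_!\,s^*A\{d_j\},
\]
where $d_j$ is evaluated at the start. This gives maps $B_j:\cK_m\to\cK_{m+1}$.

\begin{lem}\label{lem:pure}
Let $\cS$ be a simple sheaf supported on $Z_{L-2}$. On $Z^\circ$ we have
\[
B_j\cS\cong\bigoplus_{\cS',k}\cS'\otimes V_{\cS',k}[-k],
\]
where $\cS'$ runs over simple sheaves, $V_{\cS',k}$ is a Frobenius module which is
pure of weight $k$, and $\dim V_{\cS',k}=\dim V_{\cS',-k}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:step}(1) and \eqref{hom}, $s$ is a projective bundle of relative
dimension $d_j$ over the $j$-regular locus of $Z_{L-2}$. By
Lemma~\ref{lem:step}(2), a step ending in $Z^\circ$ starts at a $j$-regular point.
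So $s^*\cS\{d_j\}$ is perverse and pure of weight $0$ on $s'^{-1}(Z^\circ)$. The map
$s'$ is projective. The relative hard Lefschetz theorem \cite[5.4.10]{BBD82}, for
an equivariant line bundle, gives the symmetry and splits the direct image into
its shifted perverse cohomology sheaves. These decompose as stated by
\cite[5.3.8, 5.3.9]{BBD82}.
\end{proof}

Let $A^\circ$ be the extension by zero of $A|_{Z^\circ}$. Put
\[
\cF_\emptyset=(\Ql)_{Z_0}\{\dim\cE\},\qquad \cF_{j\bi}=(B_j\cF_\bi)^\circ,
\]
and let $\cF'_{j\bi}$ be the cone of $\cF_{j\bi}\to B_j\cF_\bi$.

\begin{lem}\label{lem:gram}
For words of length at most $2r$ the following hold.
\begin{enumerate}
\item $(\cF_\bi,\cF_\bj)_Z-(B_\bi1_\zeta,B_\bj1_\zeta)$ has degree at most $C-4t$
in $v$.
\item $\cF'_{j\bi}\in{}^pD^{\le C-2t}$.
\item The coefficients of $\cS$ and $\mathbb D\cS$ in $[\cF_\bi]$ are equal.
\end{enumerate}
\end{lem}

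\begin{proof}
Let $Y_\bi$ be the variety of sequences of steps of type $\bi$ which start in $Z_0$
and stay in $Z^\circ$. Then $\cF_\bi$ is the direct image with compact supports of
$\Ql\{n_\bi\}$ along the endpoint map, for an integer $n_\bi$. Put
$n=n_\bi+n_\bj$ and $Y=Y_\bi\times_ZY_\bj$. Then
\[
(\cF_\bi,\cF_\bj)_Z=v^{-n}[R\Gamma_c(Y,\Ql)],\qquad
(F_\bi,F_\bj)_Z=(\pm\sqrt q)^{-n}|Y(\F_q)| .
\]
Let $g(v)=v^n(B_\bi1_\zeta,B_\bj1_\zeta)$, expanded in $v^{-1}$.
Proposition~\ref{prop:count} holds for both square roots. Hence the odd part of $g$
has degree at most $n+2C-4t$, and the even part approximates $|Y(\F_q)|$ to within
$q^{n/2+C-2t}$.

Now let $q=|\F|^k$, so that $|Y(\F_q)|=\sum m_\alpha\alpha^k$, summed over the
eigenvalues of Frobenius. A finite sum $\sum m'_\alpha\alpha^k$ which is $O(a^k)$
has $m'_\alpha=0$ for $|\alpha|>a$. So the virtual eigenvalues of weight greater
than $n+2C-4t$ are the powers of $|\F|$ prescribed by $g$. This proves (1).

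Similarly, $\cF'_{j\bi}$ is the direct image of $\Ql\{n'\}$, where $n'=n_{j\bi}$,
from the variety $Y'$ of sequences whose last point alone is not regular.
Proposition~\ref{prop:count} and the Lang--Weil estimate give
$\dim Y'\times_ZY'\le n'+C-2t$. The $k$th cohomology sheaf of $\cF'_{j\bi}$ is
supported where the fibre of $Y'\to Z$ has dimension at least $(k+n')/2$. This
locus has dimension at most $C-2t-k$, which proves (2).

Fix an isomorphism $\Ql\cong\mathbb C$. A perverse sheaf pure of weight $0$ and its
Verdier dual have complex conjugate trace functions \cite[Lemma~1.8.1]{Ka05}. Up
to a shift and twist, $\cF_\bi$ has integer traces. Since traces determine the
class, (3) follows.
\end{proof}

\subsection{Negligible sheaves}

\begin{Def}
Put $\cN_0=\emptyset$. For $1\le m\le r$, let $\cN_m$ be the set of simple sheaves
supported on $Z_m$ which either vanish on $Z^\circ$, or occur as a composition
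factor of ${}^pH^*(B_j\cS)$ for some $j\in I$ and $\cS\in\cN_{m-1}$. Let $\oK_m$ be
the quotient of $\cK_m$ by the span of $\cN_m$.
\end{Def}

By induction, $\cN_{m-1}\subset\cN_m$. The simple sheaves outside $\cN_m$ form a
basis of $\oK_m$, and we define a bar involution by fixing them. The operators
$B_j$ descend to maps $\oK_{m-1}\to\oK_m$. By Lemma~\ref{lem:pure}, their matrix
coefficients are positive and bar-invariant. In $\oK_{|\bi|}$ we have
$[\cF_\bi]=B_\bi[\cF_\emptyset]$.

The following lemma is the reason that the canonical basis survives in $\oK_m$.

\begin{lem}\label{lem:null}
Let $\cS\in\cN_m$ and $|\bi|\le2r-m$. Then $H_c^k(Z,\cF_\bi\otimes\cS)=0$ for
$k>C-2t$. In particular, $(\cF_\bi,\cS)_Z$ has degree at most $C-2t$.
\end{lem}

\begin{proof}
We use induction on $m$. If $\cS$ vanishes on $Z^\circ$, then
$\cF_\bi\otimes\cS=0$. Otherwise, by Lemma~\ref{lem:pure}, there are
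$\cS'\in\cN_{m-1}$, $j\in I$ and $a\ge0$ such that $\cS[-a]$ is a direct summand of
$B_j\cS'$ on $Z^\circ$, over $\overline\F$. As $\cF_\bi$ vanishes outside
$Z^\circ$, it suffices to prove the vanishing for $\cF_\bi\otimes B_j\cS'$.

By the projection formula and \eqref{adj}, the complexes
\[
R\Gamma_c(Z,\cF_\bi\otimes B_j\cS')\quad\text{and}\quad
R\Gamma_c(Z,B_{\tau j}\cF_\bi\otimes\cS')
\]
agree up to a twist and a shift of size at most $C$. The complex $B_{\tau j}\cF_\bi$
is an extension of $\cF'_{\tau j\,\bi}$ by $\cF_{\tau j\,\bi}$. The induction
hypothesis applies to the latter. Lemma~\ref{lem:gram}(2) and \eqref{van} apply to
the former. This proves the vanishing. The last assertion follows because
$\cF_\bi\otimes\cS$ has weights at most $0$.
\end{proof}

\begin{lem}\label{lem:int}
If $u\in\Ui1_\zeta$ is a divided monomial of degree at most $m\le r$, then the
corresponding polynomial in the operators $B_j$ sends $[\cF_\emptyset]$ into
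$\oK_m$.
\end{lem}

\begin{proof}
We show that each $\imath$divided power preserves integrality on $Z^\circ$. Let
$T_a$ be the operator defined by the variety of pairs with
$U/(U\cap U')\cong S_j^a$. It maps $\cK_k$ to $\cK_{k+a}$.

Let $\tau j\ne j$. For such a pair, with $H=U\cap U'$, the module $H^\perp/H$ is
semisimple. So the sequences of $a$ steps from $U$ to $U'$ correspond to the
complete flags in $U_j/H_j$. Hence $B_j^a$ is $[a]!\,T_a$, up to a power of $v$.

Let $\tau j=j$. A $j$-step changes only $U_j$. It therefore preserves
$j$-regularity, the number $n=p_j(z)$, and the image $D\subset U_j$ of the arrows
ending at $j$. Conversely, replacing $U_j$ by any maximal isotropic subspace
containing $D$ gives a Lagrangian submodule. On the $j$-regular locus,
$D^\perp/D$ has dimension $2n$, so the steps are the edges of the dual polar graph
of type $D_n$. By \cite[9.4.3]{BCN89},
\[
T_1T_a=(1+q+\dots+q^a)T_{a+1}+(q^{a-1}+\dots+q^{n-1})T_{a-1}\qquad(1\le a\le n).
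\]
Put $t_a=v^{-a(n-a)-a(a-1)/2}T_a$. Then $t_0=1$, $t_1=B_j$, and
\[
B_jt_a=[a+1]\,t_{a+1}+v^{2a-n-1}[n-a+1]\,t_{a-1}.
\]
This is also the formula for the action of $F_j+v^{-1}E_jK_j^{-1}$ on the vectors
$F_j^{(a)}\eta_n$ of $V(n)$. After a word of weight $\nu$ has been applied, we have
$n=p_j(\nu)$, which has the parity prescribed by $\zeta-\bar\nu$. By \eqref{rank1},
the $\imath$divided power acts on the $j$-regular locus as an $\A$-combination of
the $t_k$.
\end{proof}

\subsection{The canonical basis}

\begin{thm}\label{thm:real}
Fix $\zeta,p^0,r$ and $L\ge2r+2$, and let $t$ be sufficiently large. For
$m\le r$ there is a linear map
\[
\pi_m:\Ui_{\zeta,m}\longrightarrow\Q(v)\otimes_\A\oK_m,\qquad
B_\bi1_\zeta\mapsto B_\bi[\cF_\emptyset].
\]
There are pairwise distinct simple sheaves $\cS_b\notin\cN_r$, for $b\in\B$ with
$\hgt b\le r$, such that $\pi_m(b_\zeta)=[\cS_b]$ whenever $\hgt b\le m$. For
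$b\in\B_\nu$, we have $\dimv U=\dimv P+\tau\nu-\nu$ on the support of $\cS_b$.
\end{thm}

\begin{proof}
Fix $m$. Let $\mathcal W$ be the $\Q(v)$-space with basis the words of length at
most $m$. For $x=\sum x_\bi\bi\in\mathcal W$ write
\[
\sigma(x)=\sum x_\bi[\cF_\bi]=\sum_\cS c_\cS(x)[\cS]\in\Q(v)\otimes_\A\cK_m .
\]
The kernel of $\mathcal W\to\Ui_{\zeta,m}$ is stable under the bar involution.
Choose a basis of it with bar-invariant coefficients in $\A$. For each $b$ with
$\hgt b\le m$, choose a lift $x_b\in\mathcal W$ of $b_\zeta$ which is an
$\A$-combination of divided monomials, using Lemma~\ref{lem:tri}(2). These finitely
many elements do not depend on $t$.

Let $x,y$ be among them. By Lemmas~\ref{lem:gram}(1) and~\ref{lem:null}, for $t$
large we have, modulo $v^{-1}\Q[[v^{-1}]]$,
\begin{equation}\label{approx}
(\sigma x,\sigma y)_Z\equiv(x,y),\qquad
(\sigma x,\cS)_Z\equiv0\quad\text{for all }\cS\in\cN_m .
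\end{equation}
By \eqref{orth} and Lemma~\ref{lem:gram}(3), the leading coefficient of
$(\sigma x,\sigma x)_Z$ is a sum of squares. More precisely, if $\sigma x\ne0$,
then the degree of $(\sigma x,\sigma x)_Z$ is twice the largest degree of the
$c_\cS(x)$.

Let $x$ belong to the chosen basis of the kernel. Then all $c_\cS(x)$ have negative
degree. For $\cS\notin\cN_m$, the Laurent polynomial $c_\cS(x)$ is bar-invariant,
and so it vanishes. Thus $\pi_m$ is well defined. It commutes with the bar
involutions.

Now take $x=x_b$. By Lemma~\ref{lem:tri}(1) and \eqref{approx}, each $c_\cS(x_b)$
lies in $\Q[[v^{-1}]]$. Let $n_{b,\cS}$ be its constant term. Then
\[
\sum_\cS n_{b,\cS}\,n_{b',\cS}=\delta_{b,b'},\qquad
n_{b,\cS}=0\quad\text{for }\cS\in\cN_m .
\]
For $\cS\notin\cN_m$, the coefficient $c_\cS(x_b)$ lies in $\A$ by
Lemma~\ref{lem:int}, and it is bar-invariant since $b_\zeta$ is. So it equals the
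integer $n_{b,\cS}$. It follows that $\pi_m(b_\zeta)=\pm[\cS_b]$ for pairwise
distinct $\cS_b\notin\cN_m$.

To determine the sign, let $b\in\B_\nu$, and choose a word $\bi$ of weight $\nu$
such that $b$ occurs in $\theta_\bi$. By (L1) and Lemma~\ref{lem:tri}(3), the
coefficient of $b_\zeta$ in $B_\bi1_\zeta$ is a nonzero element of $\Ap$. Since
$B_\bi[\cF_\emptyset]$ is positive, the sign is $+$. This also shows that $\cS_b$
occurs in $[\cF_\bi]$, which gives the assertion on its support.

Finally, the natural map $\oK_m\to\oK_r$ intertwines $\pi_m$ and $\pi_r$, and sends
each basis element to itself or to zero. So $\cS_b$ does not depend on $m$.
\end{proof}

In particular, an element $u\in\Ui_{\zeta,m}$ is positive if and only if $\pi_m(u)$
is positive.

\part{Positivity}\label{part2}

\section{Positivity with respect to multiplication}\label{sec:mult}

In this section we define a convolution product by moving the origin, and show
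that it preserves purity up to negligible sheaves.

\subsection{Convolution}

Let $b\in\B_\nu$ have height $m'$, and put $\zeta'=\zeta-\bar\nu$. Fix $m\ge0$, and
set $r=m+m'$, $L=2r+2$ and $L'=2m+2$. We use the two varieties
\[
Z=Z(p,L),\qquad Z'=Z(p(\nu),L'),
\]
and mark the objects attached to $Z'$ by a prime. Take $t$ so large that
Theorem~\ref{thm:real} applies to $Z$ with $(\zeta,r)$ and to $Z'$ with
$(\zeta',m)$.

Let $O\subset Z^\circ\cap Z_{m'}$ be the open and closed subvariety where
$\dimv U=\dimv P+\tau\nu-\nu$. For $(e,U_1)\in O$ put $N_1=J^{L'}U_1$. By
Lemma~\ref{lem:origin}, $U_1/N_1\cong P'$. Choosing such an isomorphism and a
graded Lagrangian complement identifies $(N_1^\perp/N_1,U_1/N_1)$ with some
$(M_{e'},P')$, uniquely up to $G'$. The spaces $J^aU_1$, for $a\le L'$, have
constant dimension on $O$, so these choices can be made locally in families. We
obtain a $G$-invariant morphism $O\to[\cE'/G']$.

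The fibre product $W=O\times_{[\cE'/G']}[Z'_m/G']$ is the variety of triples
$(e,U_1,U)$, where $(e,U_1)\in O$ and $U\subset M_e$ is a Lagrangian submodule with
$\dim U_1/(U_1\cap U)\le m$. Indeed, such a $U$ contains $J^mU_1\supset N_1$. Let
\[
f_1:W\to O,\qquad f_2:W\to[Z'_m/G'],\qquad f_3:W\to Z_r
\]
be the projections, the last being $(e,U_1,U)\mapsto(e,U)$. For a complex $A$
supported on $Z'_m$ put
\[
\Psi A=f_{3!}(f_1^*\cS_b\otimes f_2^*A)\{-\dim\cE'\}.
\]

\begin{lem}\label{lem:conv}
Let $A$ be supported on $Z'_n$, with $n\le m$.
\begin{enumerate}
\item $\Psi A$ is supported on $Z_{n+m'}$, and $\Psi\cF'_\emptyset=\cS_b^\circ$.
\item If $n<m$, then $\Psi B_jA\cong B_j\Psi A$.
\item $\Psi A|_{Z^\circ}$ is obtained from $A|_{Z'^\circ}$ by a triangulated
functor.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the definition and the inequality
\[
\dim P/(P\cap U)\le\dim P/(P\cap U_1)+\dim U_1/(U_1\cap U).
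\]
For a point of $W$ we have $JU\supset J^{m+1}U_1\supset N_1$, so that
$\Hom(U,S_j)=\Hom(U/N_1,S_j)$. The numbers $p_j$ attached to $U$ in $Z$ and to
$U/N_1$ in $Z'$ are also equal. Hence, by Lemma~\ref{lem:step}(1) and \eqref{hom},
the steps starting at $U$, the shifts $d_j$, and regularity are the same in the two
varieties. Parts (2) and (3) follow by base change and the projection formula.
\end{proof}

\subsection{Purity up to negligible sheaves}

Call a complex $A$ supported on $Z_n$ \emph{$n$-pure} if each composition factor of
each ${}^pH^kA$ has weight $k$ or is a twist of an element of $\cN_n$. This
property depends only on $A|_{Z^\circ}$, and it passes to extensions and to direct
summands. It implies that $[A]\in\oK_n$ is positive.

An $n$-pure complex is an iterated extension of its shifted composition factors.
So by Lemma~\ref{lem:pure} and the definition of $\cN_{n+1}$, the functor $B_j$
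sends $n$-pure complexes to $(n+1)$-pure complexes.

\begin{lem}\label{lem:psi}
Let $n\le m$.
\begin{enumerate}
\item If $\cS\in\cN'_n$, then all composition factors of ${}^pH^*(\Psi\cS)$ belong
to $\cN_{n+m'}$.
\item If $a\in\B$ has height $n$, then $\Psi\cS'_a$ is $(n+m')$-pure.
\end{enumerate}
\end{lem}

\begin{proof}
Both parts are proved by induction on $n$. Suppose that a simple sheaf $\cS$ does
not vanish on $Z'^\circ$ and occurs in $B_j\mathcal T$, where $\mathcal T$ is a
simple sheaf supported on $Z'_{n-1}$. By Lemmas~\ref{lem:pure} and~\ref{lem:conv},
there is a nonzero Frobenius module $V$, pure of some weight $k$, such that
\begin{equation}\label{summand}
\Psi\cS\otimes V[-k]\ \text{ is a direct summand of }\ B_j\Psi\mathcal T\
\text{ on }Z^\circ .
\end{equation}

For (1), if $\cS$ vanishes on $Z'^\circ$, then $\Psi\cS$ vanishes on $Z^\circ$.
Otherwise we apply \eqref{summand} with $\mathcal T\in\cN'_{n-1}$. By induction the
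composition factors of $\Psi\mathcal T$ lie in $\cN_{n-1+m'}$. Hence those of
$B_j\Psi\mathcal T$ lie in $\cN_{n+m'}$, and so do those of $\Psi\cS$.

For (2), the case $n=0$ is Lemma~\ref{lem:conv}(1). For $n>0$, choose $j\in I$ and
$a'\in\B$ such that $a$ occurs in $\theta_ja'$. By Lemma~\ref{lem:tri}(3) and
Theorem~\ref{thm:real}, $\cS'_a$ occurs in $B_j\cS'_{a'}$. We apply
\eqref{summand} with $\mathcal T=\cS'_{a'}$. The complex $B_j\Psi\mathcal T$ is
$(n+m')$-pure by induction, and hence so is $\Psi\cS'_a$.
\end{proof}

\begin{thm}\label{thm:mult}
The product of any two elements of $\Bi$ is positive.
\end{thm}

\begin{proof}
A nonzero product has the form $a_{\zeta'}b_\zeta$, with $b,\zeta'$ as above and
$a\in\B$ of some height $m$. By Lemma~\ref{lem:psi}(1), $\Psi$ induces a map
$\oK'_m\to\oK_r$. Write $a_{\zeta'}=\sum c_\bi B_\bi1_{\zeta'}$, with $|\bi|\le m$.
By Theorem~\ref{thm:real} and Lemma~\ref{lem:conv},
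\[
\pi_r(a_{\zeta'}b_\zeta)=\sum c_\bi B_\bi[\cS_b]
=\sum c_\bi B_\bi[\Psi\cF'_\emptyset]
=\Psi\,\pi'_m(a_{\zeta'})=[\Psi\cS'_a].
\]
This class is positive by Lemma~\ref{lem:psi}(2). The theorem is proved.
\end{proof}

\section{Positivity with respect to comultiplication}\label{sec:comult}

In this section we realize the comultiplication and the imbedding into $\dot\U$ by
hyperbolic localization, and deduce the positivity of the bilinear form.

\subsection{Hyperbolic localization}

Let $\zeta'\in\X_\imath$ and $\lambda\in\X$, and put $\zeta=\zeta'+\bar\lambda$.
The comultiplication has the component
\[
\Delta_{\zeta',\lambda}:\Ui1_\zeta\to\Ui1_{\zeta'}\otimes\dot\U1_\lambda,\qquad
u1_\zeta\mapsto\Delta(u)(1_{\zeta'}\otimes1_\lambda).
\]
In the notation of Section~\ref{sec:diag}, formula \eqref{param} gives
\begin{equation}\label{coprod}
\Delta(B_j)(1_{\zeta'}\otimes1_\lambda)=
\big(B_{(j,1)}+v^{-\lambda_j}B_{(j,0)}
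+v^{\vs_j-\zeta'_j-\lambda_j}B_{(j,-1)}\big)(1_{\zeta'}\otimes1_\lambda).
\end{equation}

Let $\hat Z$ be the variety attached to the quiver $Q\times\{-1,0,1\}$ and to a
vector $(\bar p^{-1},\bar p^0,\bar p^1)$ representing $(\zeta',\lambda)$. Thus
$\bar p^0$ represents $\zeta'$, and $\bar p^1_j-\bar p^{-1}_{\tau j}=\lambda_j$.
Then $p=\sum_a\bar p^a$ represents $\zeta$. Fix $r$ and $L=2r+2$. Add a large even
constant to all entries of the $\bar p^a$, so that Theorem~\ref{thm:real} applies to
both $\hat Z$ and $Z=Z(p,L)$.

We have $P=\bigoplus P^a$, where $P^a=P(\bar p^a,L)$. Let $\mathbb G_m\subset G$ act
on $P^a$ with weight $a$. Its weight spaces in $P\oplus P^*$ are
$M^a=P^a\oplus(P^{-a})^*$, and its fixed locus in $Z$ is $\hat Z$. A fixed point is
regular in $Z$ if and only if it is regular in $\hat Z$. The $j$-steps between
fixed points are the $(j,a)$-steps of $\hat Z$, for the three values of $a$.

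A point $z=(e,U)$ has a limit as the parameter tends to $0$ if and only if $e$ has
nonnegative weights. In that case the $M^{\ge a}$ are submodules of $M_e$, and the
limit of $U$ is its associated graded module $\bigoplus U^a$. Let $Z^+$ be the
disjoint union of the attracting sets, with its maps $\iota:Z^+\to Z$ and
$\lim:Z^+\to\hat Z$. Put $\Res=\lim_!\iota^*$.

By Braden's theorem \cite[Theorem~8]{Br03}, applied in an ambient smooth variety,
$\Res$ sends equivariant pure complexes of weight $0$ to pure complexes of
weight $0$. Thus $[\Res\cS]$ is positive for every simple sheaf $\cS$. The sets
$Z_m$ and $Z\setminus Z^\circ$ are closed and stable, so $\Res$ preserves the
property of being supported on them.

On $\hat Z$ we write $p^a_j$ for the locally constant function $p_{(j,a)}(z)$.

\begin{lem}\label{lem:res}
For $A$ supported on $Z_{r-1}$, we have on $\hat Z^\circ$
\[
[\Res B_jA]=\sum_aB_{(j,a)}\,v^{\epsilon_a}[\Res A],\qquad
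\epsilon_a=\sum_{c<a}p_j^c-\sum_{c>a}p_j^c .
\]
\end{lem}

\begin{proof}
We check this on functions. Let $z_0'\in\hat Z^\circ$, and let $z\to z'$ be a
$j$-step with $\lim z'=z'_0$. Then $z$ has a limit $z_0$, and $z_0\to z'_0$ is a
$(j,a)$-step for a unique $a$. By Lemma~\ref{lem:step}(2), $z_0$ is $j$-regular.

Fix $z$ and $z_0'$. The filtration of $U$ induces a filtration of $\Hom(U,S_j)$,
whose graded pieces inject into the spaces $\Hom(U^c,S_j)$. These have dimension
$p_j^c$, while $\dim\Hom(U,S_j)\ge\sum_cp_j^c$ by \eqref{hom}. So the injections
are bijective.

The step $z_0\to z'_0$ is given by a nonzero $\phi_0\in\Hom(U^a,S_j)$. The possible
$z'$ correspond to the $\phi\in\Hom(U,S_j)$ which vanish on $U\cap M^{>a}$ and induce
$\phi_0$. Their number is $q^{\sum_{c<a}p_j^c}$. The normalizations of $B_j$ and
$B_{(j,a)}$ differ by the factor $v^{-\sum_{c\ne a}p_j^c}$. The lemma follows.
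\end{proof}

We now renormalize $\Res$. On $\hat Z$ put $\beta=\dimv P^1-\dimv U^1$ and
$\gamma=\dimv U^0-\dimv P^0$. Then
\[
p_j^0=\bar p_j^0+\langle\gamma,j\rangle,\qquad
p_j^{-1}=\bar p_j^{-1}+\langle\tau\beta,j\rangle .
\]
Define a locally constant function
\[
\mu=(\bar p^0+\bar p^{-1}|\beta)-(\bar p^{-1}|\gamma)
+\langle\gamma,\beta\rangle+\chi(\beta).
\]
The following table gives its increment along a $(j,a)$-step, computed from
\eqref{chi}. All entries are evaluated at the start of the step.
\[
\begin{array}{c|c|c|c}
a&\text{change}&\text{increment of }\mu&\epsilon_a-\text{increment}\\ \hline
1&\beta\mapsto\beta+j&p^0_j+p^{-1}_j&0\\
0&\gamma\mapsto\gamma+\tau j-j&p^{-1}_j-p^{-1}_{\tau j}&-(p^1_j-p^{-1}_{\tau j})\\
-1&\beta\mapsto\beta-\tau j&-p^0_{\tau j}-p^{-1}_{\tau j}-\vs_j&
\vs_j-(p^0_j-p^0_{\tau j})-(p^1_j-p^{-1}_{\tau j})
\end{array}
\]
On the support of a monomial, the numbers $p_j^a$ represent its left weight. So the
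last column consists of the exponents in \eqref{coprod}.

The attracting set in $Z_0$ is a vector bundle over $\hat Z_0$. Hence there is an
integer $\mu_0$ such that the map $\rho[A]=v^{\mu_0-\mu}[\Res A]$ satisfies
$\rho[\cF_\emptyset]=[\hat\cF_\emptyset]$. By Lemma~\ref{lem:res} and the table,
\begin{equation}\label{rho}
\rho\circ B_j=\Delta(B_j)\circ\rho\quad\text{on }\hat Z^\circ .
\end{equation}

\subsection{Positivity}

\begin{thm}\label{thm:comult}
For $b\in\B$, the element $\Delta_{\zeta',\lambda}(b_\zeta)$ is positive in the
basis $\Bi\otimes\dot\B$. If $\zeta=\bar\lambda$, then
$b_\zeta1_\lambda\in\dot\U$ is positive in the basis $\dot\B$.
\end{thm}

\begin{proof}
Take $r=\hgt b$. We first show by induction on $m$ that $\rho$ maps $\cN_m$ into the
span of $\hat\cN_m$. This is clear for sheaves which vanish on $Z^\circ$. Let
$\cS'\in\cN_{m-1}$. By Lemma~\ref{lem:pure}, we have
$[B_j\cS']=\sum n_\cS[\cS]$ on $Z^\circ$, with $n_\cS\in\Ap$. By \eqref{rho} and the
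induction hypothesis, $\sum n_\cS\,\rho[\cS]$ lies in the span of $\hat\cN_m$. Each
$\rho[\cS]$ is positive, so no cancellation occurs. Hence $\rho[\cS]$ lies in that
span whenever $n_\cS\ne0$, as required.

Thus $\rho$ descends to the quotients. By \eqref{rho}, the maps $\rho\circ\pi_r$ and
$\hat\pi_r\circ\Delta_{\zeta',\lambda}$ agree on monomials. Therefore
\[
\hat\pi_r(\Delta_{\zeta',\lambda}(b_\zeta))=\rho[\cS_b],
\]
which is positive. Theorem~\ref{thm:real} for $\hat Z$ gives the first assertion.

For the second, take $\bar p^0=0$ and use the quiver $Q\times\{-1,1\}$. Then
$M^0=0$, $\gamma=0$ and $p^0_j=0$, and there are no $(j,0)$-steps.
Lemma~\ref{lem:res} and the rows $a=\pm1$ of the table remain valid. They now give
the exponents in
$B_j1_\lambda=(F_j+v^{\vs_j-\lambda_j}E_{\tau j})1_\lambda$. So the same argument
applies to the map $u\mapsto u1_\lambda$.
\end{proof}

\begin{cor}\label{cor:form}
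For every dominant $\lambda$ with $\bar\lambda=\zeta$, the vector
$b_\zeta\eta_\lambda$ is positive in the canonical basis of $V(\lambda)$. Moreover,
$(b_\zeta,b'_\zeta)\in\delta_{b,b'}+v^{-1}\N[[v^{-1}]]$.
\end{cor}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:comult} and (L2). Letting
$\lambda\to\infty$, we obtain
$\varphi(b_\zeta)\in b+\sum_{b''}v^{-1}\N[[v^{-1}]]b''$. The second assertion now
follows from (L1).
\end{proof}

This completes the proof of Theorem~\ref{thm:A}.

\section{Stability and positivity for highest weight modules}\label{sec:stab}

In this section we deduce Theorem~\ref{thm:B} from Theorem~\ref{thm:A}. The
argument is algebraic, and begins with the trivial module. Define
$\varepsilon:\Ui1_0\to\Q(v)$ by $u\eta_0=\varepsilon(u)\eta_0$ in $V(0)$.

\begin{lem}\label{lem:counit}
We have $\varepsilon(b_0)=0$ for all $b\in\B$ with $b\neq1$.
\end{lem}

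\begin{proof}
By Corollary~\ref{cor:form}, $\varepsilon$ takes values in $\Ap$ on the canonical
basis. Choose $j\in I$ and $b'\in\B$ such that $b$ occurs in $\theta_jb'$. By
Lemma~\ref{lem:tri}(3), $b_0$ occurs in $B_jb'_0$. This element is positive, by
Theorem~\ref{thm:real} and Lemma~\ref{lem:pure}. Since $B_j$ acts by zero on $V(0)$,
we have $\varepsilon(B_jb'_0)=0$. No cancellation can occur, so
$\varepsilon(b_0)=0$.
\end{proof}

\begin{thm}\label{thm:stab}
Let $\lambda$ be dominant, $\zeta=\bar\lambda$ and $b\in\B$. If
$b^-\eta_\lambda\neq0$, then $b_\zeta\eta_\lambda$ is the corresponding
$\imath$canonical basis element of $V(\lambda)$. Otherwise
$b_\zeta\eta_\lambda=0$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:comult}, we have
$\Delta_{0,\lambda}(b_\zeta)=\sum h_{x,y}\,x\otimes y$ with $h_{x,y}\in\Ap$. Here
$x$ runs over $\Bi\cap\Ui1_0$, and $y$ over $\dot\B\cap\dot\U1_\lambda$.

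Let $\mu$ be dominant with $\bar\mu=0$. There is a $\U$-homomorphism
$V(\mu+\lambda)\to V(\mu)\otimes V(\lambda)$ sending $\eta_{\mu+\lambda}$ to
$\eta_\mu\otimes\eta_\lambda$ \cite[25.1.2]{Lu93}. Taking the coefficient of
$\eta_\mu$ in the first factor gives a linear map
$\mathrm{pr}:V(\mu+\lambda)\to V(\lambda)$. It satisfies
$\mathrm{pr}(b'^-\eta_{\mu+\lambda})=b'^-\eta_\lambda$ for all $b'\in\B$. Let
$\varepsilon_\mu(x)$ be the coefficient of $\eta_\mu$ in $x\eta_\mu$. Then
\begin{equation}\label{pr}
\mathrm{pr}(b_\zeta\eta_{\mu+\lambda})
=\sum_{x,y}h_{x,y}\,\varepsilon_\mu(x)\,y\eta_\lambda .
\end{equation}

For $\mu=0$, Lemma~\ref{lem:counit} shows that
$b_\zeta\eta_\lambda=\sum_yh_{1_0,y}\,y\eta_\lambda$. For general $\mu$ we have
$\varepsilon_\mu(1_0)=1$. Moreover, every term of \eqref{pr} is positive, by
Corollary~\ref{cor:form} and (L2). Hence both
\[
b_\zeta\eta_\lambda\quad\text{and}\quad
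\mathrm{pr}(b_\zeta\eta_{\mu+\lambda})-b_\zeta\eta_\lambda
\]
are positive.

Take $\mu=\mu'+\tau\mu'$ with $\mu'\gg0$. By Theorem~\ref{thm:BW}(2), the vector
$\mathrm{pr}(b_\zeta\eta_{\mu+\lambda})$ lies in the set \eqref{iCB}. By
Lemma~\ref{lem:tri}, $b_\zeta\eta_\lambda$ equals $b^-\eta_\lambda$ plus terms of
smaller height. Comparing coefficients, we see that $b_\zeta\eta_\lambda$ lies in
\eqref{iCB} as well. It is bar-invariant because $b_\zeta$ is.

If $b^-\eta_\lambda\ne0$, the theorem follows from the uniqueness in
Theorem~\ref{thm:BW}(1). Otherwise the coefficients of $b_\zeta\eta_\lambda$ in the
$\imath$canonical basis are bar-invariant and lie in $v^{-1}\Z[v^{-1}]$, so they
vanish.
\end{proof}

\begin{cor}\label{cor:mod}
Let $\lambda$ be dominant. Every element of $\Bi$ acts on the $\imath$canonical
basis of $V(\lambda)$ with coefficients in $\Ap$. Every $\imath$canonical basis
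element is an $\N[v^{-1}]$-combination of canonical basis elements.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:stab}, the $\imath$canonical basis consists of the nonzero
vectors $b_\zeta\eta_\lambda$. The first assertion follows from
Theorem~\ref{thm:mult}, and the second from Corollary~\ref{cor:form} and
\eqref{iCB}.
\end{proof}

\end{document}
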